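\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Cut}{\operatorname{Cut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Persistence and extinction of singularities]{Persistence and Extinction of Singularities\\ for Hamilton-Jacobi Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the smooth Hamiltonians for which the viscosity solutions of
\[
u_t(t,x)+H(\nabla u(t,x))=0,\qquad (t,x)\in(0,+\infty)\times\R^n,
\]
with $C^{1,1}$ initial data can never get rid of their singularities. This is the case if and only if $H$ is convex, concave, or, up to a linear term, a function of one variable. We also treat Hamiltonians that depend on $(t,x)$. Convexity in the momentum, without strict convexity or coercivity, makes the singularities of semiconcave solutions propagate globally along arcs. On the other hand, one point where the Hessian in the momentum is indefinite suffices to produce a classical solution that becomes singular and then classical again. As an application, we prove the local contractibility, and find the homotopy type, of the cut locus of any closed subset of a complete sub-Riemannian manifold without abnormal minimizers.
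\end{abstract}

\maketitle

\section{Introduction}

The value functions of optimal control problems and of differential games solve, in the viscosity sense of \cite{CL}, equations of the form
\begin{equation}\label{HJ}
u_t(t,x)+H\big(t,x,\nabla u(t,x)\big)=0 .
\end{equation}
In control theory $H(t,x,p)$ is convex in $p$, but the matrix $H_{pp}$ is degenerate for control-affine systems with fewer controls than state variables. In game theory $H$ need not be convex at all. In both cases a solution that is initially classical may develop \emph{singularities}, that is, points of non-differentiability. This paper is about whether they can later disappear.

For Tonelli Hamiltonians, which are superlinear in $p$ and satisfy $H_{pp}>0$, the answer is known. Singularities propagate for a short time along generalized characteristics, see \cite{AC2} and \cite{CY}. Propagation for all times was obtained in one space dimension in \cite{D}, for concave solutions in \cite{AC1}, and for Riemannian distance functions in \cite{ACNS}. Cannarsa, Mazzola and Sinestrari \cite{CMS} asked under which conditions such a \emph{persistence of singularities} holds, and proved it for positive definite quadratic forms $H(p)$, see also \cite{Al}. General Tonelli Hamiltonians were then treated by Cannarsa and Cheng \cite{CC} and by Cannarsa, Cheng and Fathi \cite{CCF1,CCF2}, who also proved that the singular set is locally contractible and found its homotopy type. Recent developments in the same class can be found in \cite{CCHW} and \cite{CCHWei}.

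Much less is known outside this class. The method of \cite{CC,CCF1,CCF2} rests on the smoothness and uniform convexity of the minimal action for short times, and both properties fail already in the Heisenberg group. The extension of the theory to nonconvex Hamiltonians is among the open problems collected in \cite{CH}. It was observed in \cite{HN} that singularities may cease when $H(t,p)$ switches from concave to convex as time increases, but this mechanism is not available for the equation considered in \cite{CMS}, namely
\begin{equation}\label{HJ0}
u_t+H(\nabla u)=0\quad\text{in }(0,+\infty)\times\R^n,\qquad u(0,\cdot)=u_0 .
\end{equation}

In this paper we solve the persistence problem for \eqref{HJ0}, for every smooth $H$ and in every dimension. Let us say that $H$ has the \emph{persistence property} if, for every $u_0\in C^1(\R^n)$ with bounded and Lipschitz gradient, the viscosity solution of \eqref{HJ0} has singular points at all times $t>t_0$ as soon as it has one at a time $t_0>0$. Our main result, Theorem~\ref{th:main}, states that \emph{$H$ has the persistence property if and only if $D^2H$ is nowhere indefinite, that is, if and only if $H$ is convex, concave, or of the form $f(e\cdot p)+v\cdot p$.} This may be compared with the theorem of Roos \cite{Ro}, who characterized convex and concave Hamiltonians $H(p)$ by a different property, the coincidence of viscosity and variational solutions.

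The proof consists of three results, the first two of which hold for the general equation \eqref{HJ}.

The first one, Theorem~\ref{th:persistence}, gives global propagation along arcs for the semiconcave solutions of \eqref{HJ}, for any $C^2$ Hamiltonian that is convex in $p$. The arcs depend continuously on their starting point. This allows us to extend the topological theorems of \cite{CCF1,CCF2} to degenerate Hamiltonians (Theorem~\ref{th:topology}). In particular, in a complete sub-Riemannian manifold without abnormal minimizers, every bounded proper open subset has the homotopy type of its medial axis (Corollary~\ref{cor:SR}). The Euclidean and Riemannian cases are due to \cite{Li} and \cite{ACNS}. For Tonelli Hamiltonians our arcs are built from the intrinsic characteristics of \cite{CC}. We construct them, however, with no Lagrangian, by moving the graph of the superdifferential backward along the Hamiltonian flow, an operation studied in the Tonelli case in \cite{Be} and \cite{Ar}. The key point is a monotonicity estimate, Lemma~\ref{lm:mono}, that requires no positive lower bound for $H_{pp}$.

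The second one, Theorem~\ref{th:extinction}, shows that if $H_{pp}$ is indefinite at a single point, then some classical solution of \eqref{HJ} becomes singular and then classical again. In the main case we construct the whole life of a shock whose normal turns from a direction of compression to a direction of rarefaction.

The third one, Proposition~\ref{pr:1d}, concerns scalar conservation laws with an arbitrary $C^2$ flux and Lipschitz data: an entropy solution that is continuous at some time has had no shocks before.

Two limitations should be pointed out. Our singular arcs have square integrable velocity, but we do not claim that they are Lipschitz, or that they are generalized characteristics. Moreover, the initial datum in Theorem~\ref{th:extinction} is of class $C^{1,1}$, and we do not know whether it can always be taken in $C^\infty$.

\section{Preliminaries}

In Sections 2--4, $M$ is a smooth $N$-dimensional manifold without boundary, $\pi:T^*M\to M$ is the projection, and $F\in C^2(T^*M)$ is convex on each fiber. We consider a locally semiconcave viscosity solution $u:M\to\R$ of
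\begin{equation}\label{stat}
F(x,Du(x))=0 .
\end{equation}
Here semiconcave means that, in local coordinates, $u$ is the sum of a concave and a smooth function. Equation \eqref{HJ} corresponds to an open set $M\subset\R^{n+1}$ and to $F=\tau+H(t,x,p)$. In that case we write $Du=(u_t,\nabla u)$.

We denote by $\Sigma(u)$ the set of points where $u$ is not differentiable, and we call all other points \emph{regular}. Let $D^+u$ be the superdifferential of $u$ and let
\[
\Gamma=\{(x,p)\in T^*M:\ p\in D^+u(x)\}.
\]
We shall use the following standard facts, see \cite{CS}. The set $\Gamma$ is closed, and $\pi:\Gamma\to M$ is proper and onto. A point $x$ is regular if and only if $D^+u(x)$ is a singleton, and this is the case when a $C^1$ function touches $u$ from below at $x$. Equation \eqref{stat} holds at all regular points, and
\begin{equation}\label{sub}
F\le0\quad\text{on }\Gamma .
\end{equation}
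Finally, if $y(\cdot)$ is a Lipschitz arc, then for almost every $s$
\begin{equation}\label{chain}
\frac{d}{ds}u(y(s))=q\cdot y'(s)\qquad\forall\,q\in D^+u(y(s)).
\end{equation}

Let $\Phi_s$ be the local flow of the system $x'=F_p$, $p'=-F_x$. It is of class $C^1$ and preserves $F$. By a \emph{characteristic} we mean a piece of orbit of $\Phi$, of positive duration, contained in $\Gamma\cap\{F=0\}$. Its projection on $M$ is its \emph{base curve}. The \emph{cut locus} $\Cut(u)$ is the set of points of $M$ at which no such base curve starts. The \emph{Aubry set} $\A(u)$ is the set of points $x$ such that, for some $p$, the whole maximal forward orbit of $(x,p)$ is a characteristic.

We fix a complete Riemannian metric on $M$, and we write $B_r$ for the open Euclidean ball of radius $r$ centered at $0$. Every point of $M$ is the origin of a chart whose range contains $\overline B_4$ and such that $\overline B_4$ has Riemannian diameter at most $1$. We may also assume that, near $\overline B_4$, $u$ is $l$-Lipschitz and $u-\frac C2|x|^2$ is concave, for some $l,C\ge0$. Then
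\begin{equation}\label{monsup}
(q_1-q_2)\cdot(y_1-y_2)\le C|y_1-y_2|^2\qquad\forall\,y_i\in\overline B_4,\ q_i\in D^+u(y_i).
\end{equation}
Let $\Lambda\ge1$ be a bound for $|F|$, $|DF|$ and $\|D^2F\|$ on $W=\overline B_4\times\overline B_{l+1}$, and set
\[
\delta=\frac1{\Lambda(C+3)^2}.
\]
Since $\Lambda\delta\le1/9$, an orbit starting in $W_0=\overline B_3\times\overline B_{l+1/2}$ stays in $W$, and moves by at most $1/9$, for $|s|\le\delta$.

\section{A monotonicity estimate along the Hamiltonian flow}

Throughout this section we work in one of the above charts. Monotonicity properties of the superdifferential are the main tool in \cite{ACNS} and \cite{CMS}. We first show that \eqref{monsup} is transported by the backward flow, with a gain. The proof is a finite difference version of the comparison argument for Riccati equations.

\begin{lemma}\label{lm:mono}
Let $(y_1,q_1),(y_2,q_2)\in W_0$ satisfy $(q_1-q_2)\cdot(y_1-y_2)\le C|y_1-y_2|^2$. Let $s\in[0,\delta]$ and $(x_i,p_i)=\Phi_{-s}(y_i,q_i)$. Then
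\begin{equation}\label{mono}
|y_1-y_2|^2\le(C+2)|x_1-x_2|^2-(p_1-p_2)\cdot(x_1-x_2).
\end{equation}
\end{lemma}

\begin{proof}
Set $(\xi(r),\eta(r))=\Phi_{-r}(y_1,q_1)-\Phi_{-r}(y_2,q_2)$. Then
\[
\xi'=-A\xi-B\eta,\qquad\eta'=S\xi+A^T\eta,
\]
where $A$, $B$, $S$ are the averages of $F_{px}$, $F_{pp}$, $F_{xx}$ on the segment that joins the two orbits at time $-r$. These matrices have norm at most $\Lambda$, and $B\ge0$. Let $k(r)=C+1+r/\delta$ and $J=k|\xi|^2-\eta\cdot\xi$. Since $(\eta\cdot\xi)'=S\xi\cdot\xi-B\eta\cdot\eta$, on $[0,\delta]$ we have
\begin{align*}
J'&=B(\eta-k\xi)\cdot(\eta-k\xi)+k'|\xi|^2-(k^2B+2kA+S)\xi\cdot\xi\\
&\ge\big(\delta^{-1}-\Lambda(k+1)^2\big)|\xi|^2\ge0 .
\end{align*}
Hence $|\xi(0)|^2\le J(0)\le J(s)$, which gives \eqref{mono}.
\end{proof}

The set $\Phi_{-s}(\Gamma)$ need not be a graph, as it is in the Tonelli case. However, \eqref{mono} shows that all its points above a given $x$ come from the same fiber.

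\begin{proposition}\label{pr:R}
For every $(s,x)\in[0,\delta]\times B_1$ there is a unique point $y=R_s(x)\in B_3$ such that
\begin{equation}\label{defR}
\pi\Phi_{-s}(y,q)=x\qquad\text{for some }q\in D^+u(y).
\end{equation}
The map $(s,x)\mapsto R_s(x)$ is continuous, and $s\mapsto R_s(x)$ belongs to $W^{1,2}(0,\delta)$.
\end{proposition}

\begin{proof}
To prove existence we use Minty's parametrization of $\Gamma$. Fix $\lambda>0$ with $\lambda C<1$ and $4\lambda l\le1$. For $z\in\overline B_2$, the strictly concave function $u(y)-|y-z|^2/(2\lambda)$ has a unique maximum point $y(z)$ in $\overline B_3$, which depends continuously on $z$. Moreover $|y(z)-z|\le2\lambda l\le1/2$. So $y(z)$ is an interior point and $q(z):=(y(z)-z)/\lambda\in D^+u(y(z))$. The continuous map $\Theta(z)=\pi\Phi_{-s}(y(z),q(z))$ satisfies $|\Theta(z)-z|<1$. By Brouwer's theorem, $z\mapsto x+z-\Theta(z)$ has a fixed point in $\overline B_2$, and this gives \eqref{defR}.

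Now let $(y_i,q_i)$ satisfy \eqref{defR} for $(s_i,x_i)$, $i=1,2$, with $h=s_2-s_1\ge0$. Write $(x_i,p_i)=\Phi_{-s_i}(y_i,q_i)$ and $(x',p')=\Phi_h(x_2,p_2)=\Phi_{-s_1}(y_2,q_2)$. By \eqref{monsup} and Lemma~\ref{lm:mono},
\begin{equation}\label{two}
|y_2-y_1|^2\le(C+2)|x'-x_1|^2-(p'-p_1)\cdot(x'-x_1).
\end{equation}
Since $|x'-x_1|\le|x_2-x_1|+\Lambda h$, uniqueness and continuity follow.

Finally, take $x_1=x_2=x$. Then $x'-x=hF_p(x,p_2)+O(h^2)$ and $p'-p_2=O(h)$. Hence \eqref{two} and the convexity of $F$ give
\[
|y_2-y_1|^2\le C'h^2+hF_p(x,p_2)\cdot(p_1-p_2)\le C'h^2+h\big(F(x,p_1)-F(x,p_2)\big).
\]
Choose, for each $s$, one covector $q$ as in \eqref{defR} and set $E(s)=F(R_s(x),q)$. We have obtained the dissipation inequality
\[
\frac{|R_{s_2}(x)-R_{s_1}(x)|^2}{s_2-s_1}\le C'(s_2-s_1)+E(s_1)-E(s_2),\qquad s_1<s_2 .
\]
The sum of the left-hand sides over any partition of $[0,\delta]$ is therefore at most $C'\delta+2\Lambda$. By F.~Riesz's criterion, the arc belongs to $W^{1,2}$.
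\end{proof}

The next lemma plays the role of the maximum principle of optimal control. We prove it directly from the equation.

\begin{lemma}\label{lm:back}
If $\bar y\in B_3$ is regular, then $s\mapsto\Phi_s(\bar y,Du(\bar y))$, $s\in[-\delta,0]$, is a characteristic, and all the points of its base curve are regular.
\end{lemma}

\begin{proof}
\emph{Step 1: the orbit lies in $\Gamma$.} The set $\Gamma$ is closed, $Du$ is continuous on the set of regular points, and $u$ is twice differentiable almost everywhere. So we may assume that, for some $K\ge0$, the concave function
\[
\varphi_0(y)=u(\bar y)+Du(\bar y)\cdot(y-\bar y)-K|y-\bar y|^2
\]
satisfies $u(y)-\varphi_0(y)\ge|y-\bar y|^2$ near $\bar y$. Set $(X,P)(r,y)=\Phi_{-r}(y,D\varphi_0(y))$ for $r\in[0,\delta]$. This map is Lipschitz in $y$, so Lemma~\ref{lm:mono} yields
\[
|y-y'|^2\le c\,|y-y'|\,|X(r,y)-X(r,y')|
\]
for $y,y'$ near $\bar y$. Thus $X(r,\cdot)$ is a $C^1$ diffeomorphism of a fixed neighborhood of $\bar y$ onto its image. Let $U$ be a small closed ball centered at $\bar y$. On the tube $\mathcal T=\{(r,X(r,y)):r\in[0,\delta],\ y\in U\}$ the method of characteristics gives a $C^2$ function $\varphi$ such that
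\[
\varphi_r=F(x,D_x\varphi),\qquad\varphi(0,\cdot)=\varphi_0,\qquad D_x\varphi(r,X)=P .
\]
Let $v(r,y)=u(X(r,y))-\varphi(r,X(r,y))$. By \eqref{chain}, convexity and \eqref{sub}, for almost every $r$ and all $q\in D^+u(X)$ we have
\[
v_r=-(q-P)\cdot F_p(X,P)-F(X,P)\ge-F(X,q)\ge0 .
\]
In particular $v(r,y)\ge|y-\bar y|^2$.

Suppose that $v(\delta,\bar y)>0$. Then $v$ has a positive minimum on the set where $r=\delta$ or $y\in\partial U$, while $v(0,\bar y)=0$. Hence, for small $\varepsilon>0$, the function $u(x)-\varphi(r,x)-\varepsilon r$ attains its minimum over $\mathcal T$ at a point $(r_1,x_1)$ with $r_1<\delta$ which is not on the lateral boundary. It follows that $x_1$ is regular and $Du(x_1)=D_x\varphi(r_1,x_1)$, so that $\varphi_r(r_1,x_1)=0$. But minimality in $r$ gives $\varphi_r(r_1,x_1)\le-\varepsilon$, a contradiction.

Therefore $v(\cdot,\bar y)\equiv0$. So $\varphi(r,\cdot)$ touches $u$ from below at $X(r,\bar y)$, and $(X,P)(r,\bar y)\in\Gamma$. Moreover $F=0$ on the orbit, because $F(\bar y,Du(\bar y))=0$.

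\emph{Step 2: regularity.} Let now $\bar y$ be any regular point of $B_3$ and let $(x(s),p(s))$ be its orbit. For $z$ near $\bar y$, let $y(s)=y(s,z)$ solve $y'=F_p(y,p(s))$, $y(0)=z$. Then $y(s,\cdot)$ is a local $C^1$ diffeomorphism and $y(s,\bar y)=x(s)$. Set
\[
e(s)=u(y(s))-u(x(s))-p(s)\cdot(y(s)-x(s)).
\]
For almost every $s$ and all $q\in D^+u(y(s))$, using $F(y,q)\le0=F(x,p)$, we find
\begin{align*}
e'&=(q-p)\cdot F_p(y,p)+F_x(x,p)\cdot(y-x)\\
&\le F(x,p)-F(y,p)+F_x(x,p)\cdot(y-x)\le\Lambda|y-x|^2 .
\end{align*}
Fix $s<0$ and suppose that $p(s)+\zeta\in D^+u(x(s))$. Then
\[
e(0)\le e(s)+O(|z-\bar y|^2)\le\zeta\cdot\big(y(s,z)-y(s,\bar y)\big)+o(|z-\bar y|).
\]
This means that $p(0)+D_zy(s,\bar y)^T\zeta\in D^+u(\bar y)=\{p(0)\}$. Hence $\zeta=0$, and $x(s)$ is regular.
\end{proof}

\section{Propagation of singularities}

The local maps $R_s$ can be assembled into a global deformation of $M$.

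\begin{theorem}\label{th:flow}
There exist a lower semicontinuous function $T:M\to(0,+\infty]$ and a continuous map $\Psi:\{(s,x):0\le s<T(x)\}\to M$ with the following properties, for every $x\in M$.
\begin{enumerate}
\item[(i)] $\Psi(0,x)=x$ and $\Psi(\cdot,x)\in W^{1,2}_{\rm loc}([0,T(x)))$. If $T(x)<+\infty$, then $\Psi(s,x)$ leaves every compact subset of $M$ as $s\to T(x)$.
\item[(ii)] There are times $0=T_0<T_1<\dots$, tending to $T(x)$, such that for every $s\in[T_k,T_{k+1}]$ one has $\Psi(T_k,x)=\pi\Phi_{T_k-s}(\Psi(s,x),q)$ for some $q\in D^+u(\Psi(s,x))$.
\item[(iii)] If $s>0$ and $\Psi(s,x)$ is regular, then $\Psi(\cdot,x)|_{[0,s]}$ is the base curve of a characteristic and consists of regular points.
\end{enumerate}
\end{theorem}

We postpone the proof and derive the consequences first.

\begin{theorem}\label{th:persistence}
Let $Q\subset\R^{n+1}$ be open, let $H\in C^2(Q\times\R^n)$ be convex in $p$, and let $u$ be a locally semiconcave viscosity solution of \eqref{HJ} in $Q$. For every $(t_0,x_0)\in\Sigma(u)$ there exist $T\in(0,+\infty]$ and $\gamma\in W^{1,2}_{\rm loc}([t_0,t_0+T);\R^n)$ such that $\gamma(t_0)=x_0$ and
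\[
(t,\gamma(t))\in\Sigma(u)\qquad\forall\,t\in[t_0,t_0+T).
\]
If $T<+\infty$, then $(t,\gamma(t))$ leaves every compact subset of $Q$ as $t\to t_0+T$. If moreover $H=H(p)$ and $u$ is Lipschitz, then $(t,\gamma(t))$ converges to a point of $\partial Q$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:flow} with $M=Q$ and $F=\tau+H$. Since $t'=1$ along orbits, (ii) shows that $\Psi(s,(t_0,x_0))$ has the form $(t_0+s,\gamma(t_0+s))$. This point is singular by (iii), and (i) gives the regularity of $\gamma$ and its behavior when $T<+\infty$. If $H=H(p)$ the momentum is constant along orbits. So, for Lipschitz $u$, (ii) gives $|\gamma(t_0+s)-\gamma(t_0+T_k)|\le c(s-T_k)$ on $[T_k,T_{k+1}]$, with $c$ independent of $k$. Hence $\gamma$ has a limit when $T<+\infty$.
\end{proof}

\begin{theorem}\label{th:topology}
Assume that $\Sigma(u)\subset\Cut(u)$. Then $\Sigma(u)$ and $\Cut(u)$ are locally contractible, and the inclusions
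\[
\Sigma(u)\subset\Cut(u)\subset M\setminus\A(u)
\]
are homotopy equivalences.
\end{theorem}

\begin{proof}
Once $\Psi$ is available we can follow the scheme of \cite{CCF1}. For $0<s<T(x)$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $x$ has a neighborhood $V$ such that $T>s$ on $V$ and $\Psi(s,V)\subset\Sigma(u)$;
\item[(b)] $\Psi(\cdot,x)|_{[0,s]}$ is the base curve of a characteristic.
\end{enumerate}
Indeed, if (a) fails, then (iii) gives characteristics above $\Psi(\cdot,x_j)|_{[0,s]}$ for a sequence $x_j\to x$. They stay in a compact subset of $\Gamma$, so a subsequence converges, and (b) follows.

Let $S$ be $\Sigma(u)$ or $\Cut(u)$. By (iii), $\Psi(s,x)\in\Sigma(u)\subset S$ whenever $x\in S$ and $s>0$. Let $U$ be a neighborhood of $x\in S$. Choose $s>0$ and a coordinate ball $V\ni x$ with $\Psi([0,s]\times V)\subset U$. As (b) is excluded, we can shrink $V$ so that $\Psi(s,V)\subset S$. The inclusion $S\cap V\to S\cap U$ is homotopic to $\Psi(s,\cdot)$, which extends to a map from the contractible set $V$ into $S\cap U$. Hence this inclusion is null-homotopic, and $S$ is locally contractible.

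Next, let $O=M\setminus\A(u)$. If $y=\Psi(s,x)\in\A(u)$, then $y\notin\Cut(u)$, so $y$ is regular, and $x\in\A(u)$ by (iii). Thus $O$ is invariant under $\Psi$. If (b) holds for all $s<T(x)$, then by compactness there is a characteristic above the whole arc $\Psi(\cdot,x)$. It is a maximal forward orbit by (i), so $x\in\A(u)$. Therefore $O$ is covered by open sets $V_i$ that satisfy (a) for some times $s_i$. Let $\{\chi_i\}$ be a partition of unity on $O$ subordinate to this cover, and let $\alpha=\sum_i s_i\chi_i$. For each $x\in O$ we have $s_i\le\alpha(x)\le s_j$ for some $i,j$ with $x\in V_i\cap V_j$. Hence $\alpha(x)<T(x)$ and, by (iii), $\Psi(\alpha(x),x)\in\Sigma(u)$. The homotopy $(\lambda,x)\mapsto\Psi(\lambda\alpha(x),x)$, $\lambda\in[0,1]$, deforms $O$ into $S$ and keeps $S$ in $S$. So the inclusion $S\subset O$ is a homotopy equivalence for both choices of $S$, and the same follows for $\Sigma(u)\subset\Cut(u)$.
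\end{proof}

The assumption $\Sigma(u)\subset\Cut(u)$ holds in the Tonelli case, and also in the following situation. Let $\mathcal N$ be a connected manifold with a smooth bracket generating distribution and a metric on it, whose sub-Riemannian distance $d$ is complete. Assume that no nonconstant minimizing curve is abnormal. This is true for contact distributions, and for generic distributions of rank at least three \cite{CJT}.

Let $K\subset\mathcal N$ be nonempty and closed. Its \emph{medial axis} is the set of points that are joined to $K$ by at least two shortest paths. Its \emph{cut locus} is the set of points of $\mathcal N\setminus K$ that are interior to no shortest path from $K$. A \emph{ray} is a unit speed horizontal curve $\gamma:[0,+\infty)\to\mathcal N$ such that $d(K,\gamma(s))=s$ for all $s$.

\begin{corollary}\label{cor:SR}
The medial axis and the cut locus of $K$ are locally contractible. Both are homotopy equivalent, through the inclusion, to the complement in $\mathcal N\setminus K$ of the union of all rays. In particular, if $\mathcal N\setminus K$ is bounded, they have the homotopy type of $\mathcal N\setminus K$.
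\end{corollary}

\begin{proof}
Let $M=\mathcal N\setminus K$, $u=d(K,\cdot)$ and $F(x,p)=\frac12(|p|_x^2-1)$, where $|p|_x$ is the norm of the restriction of $p$ to the distribution. We use two known consequences of the absence of abnormal minimizers, see \cite{CR,FR,Ri}. First, $d$ is locally semiconcave outside the diagonal, and so $u$ is locally semiconcave in $M$. Second, every unit speed minimizer $\gamma:[0,L]\to\mathcal N$ is the projection of exactly one orbit of $\Phi$. This orbit lies in $\{F=0\}$, and its final covector is a supergradient of $d(\gamma(0),\cdot)$ at $\gamma(L)$.

It follows that the lift of a shortest path from $K$ is a characteristic in $M$. In particular \eqref{stat} holds at regular points, so $u$ is a viscosity solution. Conversely, $u$ grows at unit rate along the base curve of a characteristic, by \eqref{chain}. Such a curve therefore prolongs every shortest path from $K$ to its starting point into a shortest path. Hence $\Cut(u)$ is the cut locus of $K$ and, by completeness, $\A(u)$ is the set of points of $M$ that lie on a ray.

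Distinct shortest paths to $x$ have distinct final covectors, so the medial axis is contained in $\Sigma(u)$. If $x\in\Sigma(u)$, then $Du$ has two distinct limits along sequences of regular points tending to $x$. Each limit is the final covector of a shortest path to $x$, and these two paths differ because lifts are unique. So $\Sigma(u)$ is the medial axis. Finally, if a characteristic starts above $x$, then by uniqueness of lifts every shortest path to $x$ is the projection of its backward continuation. Thus $x\notin\Sigma(u)$, and Theorem~\ref{th:topology} applies.
\end{proof}

Neither the smoothness of $H$ nor the semiconcavity of $u$ can be dropped from Theorem~\ref{th:persistence}.

\medskip\noindent
{\bf Example.} Let $n=1$ and $H(p)=|p|$. Let $u_0$ be smooth and even, with $u_0'<0$ on $(0,1)$ and $u_0=0$ on $[1,+\infty)$. The solution $u(t,x)=u_0(|x|+t)$ is semiconcave, and $\Sigma(u)=(0,1)\times\{0\}$. Next, let $H(t,p)=\max\{t,0\}^3p^2$. The solution which equals $|x|$ for $t\le0$ is of class $C^1$ for $t>0$.

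\begin{proof}[Proof of Theorem~\ref{th:flow}]
Condition \eqref{defR} does not depend on the chart. Suppose that $x$ lies in the ball $B_1$ of two charts. The set of times $s$ at which the two definitions of $R_s(x)$ agree is closed and contains $0$. It is also open in the common interval of definition, by continuity and uniqueness. So the two definitions agree. By a partition of unity we find a continuous function $\theta:M\to(0,1]$ such that each $x$ lies in the ball $B_1$ of a chart with $\delta>\theta(x)$. Then $R_s(x)$ is well defined and continuous for $0\le s\le\theta(x)$.

Set $x_0=x$, $T_0=0$ and, recursively, $x_{k+1}=R_{\theta(x_k)}(x_k)$ and $T_{k+1}=T_k+\theta(x_k)$. These are continuous functions of $x$. Define $T(x)=\sup_kT_k$ and
\[
\Psi(s,x)=R_{s-T_k}(x_k),\qquad T_k\le s\le T_{k+1}.
\]
Then $T$ is lower semicontinuous and $\Psi$ is continuous. Proposition~\ref{pr:R} gives (ii) and the first part of (i). If $T(x)<+\infty$, then $\theta(x_k)\to0$, so $x_k$ leaves every compact set. So does $\Psi(s,x)$, which stays within distance $1$ of $x_k$ for $s\in[T_k,T_{k+1}]$.

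To prove (iii), suppose that $y=R_\sigma(z)$ is regular, with $\sigma>0$. Then $q=Du(y)$ in \eqref{defR}. By Lemma~\ref{lm:back}, $r\mapsto\Phi_{r-\sigma}(y,Du(y))$, $r\in[0,\sigma]$, is a characteristic whose base curve starts at $z$ and consists of regular points. By the uniqueness in Proposition~\ref{pr:R}, this curve is $r\mapsto R_r(z)$. We apply this remark to the successive pieces of $\Psi(\cdot,x)|_{[0,s]}$, starting from the last one. The resulting characteristics match, because at each junction $x_k$ both momenta equal $Du(x_k)$.
\end{proof}

\section{Extinction of singularities}

We now give up convexity. The boundedness assumption in the next theorem is automatic when $H=H(p)$.

\begin{theorem}\label{th:extinction}
Let $H\in C^\infty(\R\times\R^n\times\R^n)$ be bounded, with each of its derivatives, on $\R\times\R^n\times B_R$ for every $R>0$. Assume that $H_{pp}(t_0,x_0,p_0)$ has a positive and a negative eigenvalue. Then there exist $\delta>0$ and a Lipschitz, semiconcave viscosity solution $u$ of \eqref{HJ} on $[t_0-\delta,t_0+\delta]\times\R^n$ such that the functions $u(t_0\pm\delta,\cdot)$ have Lipschitz gradient and
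\[
\emptyset\ne\Sigma(u)\subset(t_0,x_0)+B_{\delta/2}.
\]
\end{theorem}

The solution will be an envelope over a parameter $q$, which measures the amplitude of a wave. In the main case a shock is born and grows until it becomes tangent to the characteristics on one side. From then on it emits characteristics, and shrinks to nothing. Tangential emission is a classical feature of nonconvex problems, see \cite{Da} and \cite{Me}. The following lemma will produce the emitted wave. We write $X=(t,x)$ and $P=(\tau,p)$. The symbol $D$ denotes the gradient in $X$, and $z$ is a vector of parameters.

\begin{lemma}\label{lm:cubic}
Let $f,\omega,\mu$ be smooth functions of $(X,z)$ near the origin, and let $E(X,P,z)$ be smooth near $(0,Df(0),0)$. Assume that $E(X,Df,z)=\mu\omega^2$ and that, at the origin, $\omega=0$ and $E_P\cdot D\omega>0$. Then there is a smooth function $c(X,z)$, with the same sign as $\mu$ at the origin, such that near the origin
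\[
E\big(X,D(f-c\,\omega^3),z\big)=0 .
\]
\end{lemma}

\begin{proof}
The Cauchy problem $E(X,D\tilde f,z)=0$, with $\tilde f=f$ and $D\tilde f=Df$ on $\{\omega=0\}$, is compatible and noncharacteristic. It has a local solution which is smooth in $(X,z)$, and $f-\tilde f=\tilde c\,\omega^2$ with $\tilde c$ smooth. Subtracting the two equations we get $\tilde V\cdot D(\tilde c\,\omega^2)=\mu\omega^2$, where $\tilde V$ is the average of $E_P$ between $D\tilde f$ and $Df$. That is, $2\tilde c\,\tilde V\cdot D\omega+\omega\tilde V\cdot D\tilde c=\mu\omega$. Hence $\tilde c=c\,\omega$ with $c$ smooth, and $3c\,\tilde V\cdot D\omega=\mu$ on $\{\omega=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:extinction}]
We may assume that $(t_0,x_0)=0$. It is enough to construct a semiconvex solution, because the change $u\to-u$, $H(X,p)\to-H(X,-p)$ preserves the assumptions. Set $F(X,P)=\tau+H(X,p)$.

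We shall define $u$ as $\max_{0\le q\le q_0}\phi(X,q)$, where $\phi$ is of class $C^1$ with bounded Lipschitz derivatives. Such a function is Lipschitz and semiconvex. Its subdifferential $D^-u(X)$ is the convex hull of the gradients $D\phi(X,q)$ at the maximum points $q$, see \cite[Section~3.4]{CS}. It is a viscosity solution provided that
\begin{equation}\label{visc}
F(X,Du(X))=0\ \text{ if }X\notin\Sigma(u),\qquad F(X,\cdot)\ge0\text{ on }D^-u(X)\ \text{ if }X\in\Sigma(u).
\end{equation}
On a hyperplane $\{t=\text{const}\}$ where $\phi$ is uniformly concave in $q$, the maximum point is unique and Lipschitz in $x$, and therefore $Du$ is Lipschitz too.

\medskip
\emph{Step 1: a dichotomy.} Let $A=H_{pp}(0,p_0)$ and choose $\nu$ such that $A\nu\cdot\nu=0$ and $A\nu\ne0$. We claim that, changing $p_0$ and $\nu$ if necessary while keeping these two conditions, we are in one of the following cases:
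\begin{enumerate}
\item[(I)] $H_{ppp}(0,p_0)[\nu,\nu,\nu]>0$;
\item[(II)] $q\mapsto H(0,p_0+q\nu)$ is affine near $q=0$.
\end{enumerate}
Indeed, let $\alpha(p,\xi)=H_{pp}(0,p)\xi\cdot\xi$. Since $\alpha_\xi(p_0,\nu)\ne0$, the set $\{\alpha=0\}$ is a hypersurface near $(p_0,\nu)$. If $\alpha_p\cdot\xi\ne0$ at one of its points, we obtain (I), possibly after reversing $\xi$. Otherwise $\alpha_p\cdot\xi$ is a smooth multiple of $\alpha$. Then $q\mapsto\alpha(p_0+q\nu,\nu)$ solves a linear homogeneous differential equation with zero initial value, and (II) holds.

\medskip
\emph{Step 2: a family of classical solutions.} Let $\chi\in C_c^\infty(\R^n)$ be equal to $1$ near $0$. Let $k\in C^\infty(\R^n)$ be equal to $|x|^2$ near $0$, positive for $x\ne0$, and equal to $1$ for large $|x|$. Set $\kappa=1$ in case (I) and $\kappa=0$ in case (II). For $|q|,|\varepsilon|\le1$, let $\varphi(X,q)$ solve \eqref{HJ} with
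\begin{equation}\label{data}
\varphi(0,x,q)=p_0\cdot x-\tfrac12K_1\chi(x)|x|^2+q\big[\chi(x)\,\nu\cdot x+q(\varepsilon-K_2k(x))-\kappa q^2\big].
\end{equation}
The constants $K_1,K_2>0$ are chosen below, and the dependence on $\varepsilon$ is omitted from the notation. By the method of characteristics, $\varphi$ is smooth in $(X,q,\varepsilon)$ on a strip $|t|\le\delta_0$, and its derivatives of positive order are bounded. Write
\[
\varphi(X,q)=w(X)+q\,g_1(X,q),\qquad g_0=g_1(\cdot,0).
\]
The functions $w$ and $g_0$ do not depend on $\varepsilon$ or $K_2$. Define
\[
G(X,P,q)=\tau+\int_0^1H_p\big(X,\nabla w(X)+\lambda qp\big)\cdot p\,d\lambda .
\]
Then
\begin{equation}\label{FG}
F(X,Dw+qP)=q\,G(X,P,q),\qquad G(X,Dg_1,q)=0 .
\end{equation}
Let $\LL=\partial_t+H_p(X,\nabla w)\cdot\nabla$ and
\[
a(X)=G_q(X,Dg_0,0)=\tfrac12H_{pp}(X,\nabla w)\nabla g_0\cdot\nabla g_0,\qquad h(X)=\partial_qg_1(X,0)-\varepsilon .
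\]
From \eqref{FG} we get $\LL g_0=0$ and $\LL h=-a$. Moreover $a(0)=0$ and $h(0,x)=-K_2k(x)$, so $h$ does not depend on $\varepsilon$. Since $\LL\nabla w=-H_x$ and $\LL\nabla g_0=-(H_{xp}+\nabla^2w\,H_{pp})\nabla g_0$, we have
\[
\LL a(0)=K_1|A\nu|^2+c_0,
\]
with $c_0$ independent of $K_1$. We fix $K_1$ so that $\LL a(0)>0$. If $y$ denotes the position at time $0$ of the integral curve of $\LL$ through $X$, then
\[
h=-K_2|y|^2-t\,\nabla a(0)\cdot y-\tfrac12\LL a(0)\,t^2+O(|X|^3).
\]
So we can fix $K_2$ in such a way that
\begin{equation}\label{hmax}
h(0)=0,\qquad Dh(0)=0,\qquad D^2h(0)<0 .
\end{equation}
Finally, $\varphi_{qq}(0,x,q)=2(\varepsilon-K_2k(x))-6\kappa q$. Hence, for any $r>0$, if $\delta$ and $|\varepsilon|$ are small enough, then
\begin{equation}\label{far}
\sup\{\varphi_{qq}(t,x,q):\ |t|\le\delta,\ |x|\ge r,\ 0\le q\le1\}<0 .
\end{equation}

\medskip
\emph{Step 3: case} (II). Take $\varepsilon=0$. At $X=0$ we have $\varphi=0$, $\nabla\varphi=p_0+q\nu$ and $\varphi_t=-H(0,p_0+q\nu)$. These expressions are affine for small $q$, so $\varphi_{qq}(\cdot,q)$ vanishes at $X=0$ together with its gradient. Moreover $\varphi_{qq}(\cdot,0)=2h$. By \eqref{hmax} and continuity, $\varphi_{qq}(X,q)\le-c|X|^2$ for $|X|\le2r$ and $0\le q\le q_0$, with suitable $c,r,q_0>0$. Choose $\delta<r$ such that \eqref{far} holds, and let $u=\max_{0\le q\le q_0}\varphi(\cdot,q)$ for $|t|\le\delta$.

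For $X\ne0$ the maximum point is unique, and $\varphi$ is uniformly concave in $q$ on $\{t=\pm\delta\}$. The set $D^-u(0)$ is the segment $\{D\varphi(0,q):0\le q\le q_0\}$, on which $F$ vanishes. Thus \eqref{visc} holds and $\Sigma(u)=\{0\}$.

\medskip
\emph{Step 4: case} (I), \emph{the emitted wave.} All the functions introduced in this step are smooth in $(X,q,\varepsilon)$ near the origin. Let $P_0=Dg_0(0)\ne0$ and $V=(1,H_p(0,p_0))$. Then $V\cdot P_0=0$. At $(0,P_0,0)$ we have $G=G_q=0$, $G_P=V$ and, by (I), $G_{qq}>0$. So $G(X,P,\cdot)$ has a nondegenerate local minimum point $\sigma(X,P)$, and
\begin{equation}\label{Gmin}
G(X,P,q)=\hat G(X,P)+\mu(X,P,q)\,(q-\sigma(X,P))^2,\qquad\mu>0 .
\end{equation}
At the origin $\partial_qg_1=0$ and $\partial_q^2g_1=-2$. So $g_1(X,\cdot)$ has a nondegenerate local maximum point $b(X)$, and
\begin{equation}\label{signb}
b(X)\ \text{ has the same sign as }\ \varepsilon+h(X).
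\end{equation}
By \eqref{hmax}, $Db=0$ at the origin. Set
\[
\ell_1(X)=g_1(X,b(X)),\qquad s_1=\sigma(X,D\ell_1),\qquad\omega=b-s_1 .
\]
Then $D\ell_1(X)=Dg_1(X,b(X))$. It follows that $G(X,D\ell_1,b)=0$, that is, $\hat G(X,D\ell_1)=-\mu\omega^2$. It also follows that $D^2\ell_1=D^2g_0$ at the origin. Differentiating $G_q(X,D\ell_1,s_1)=0$ there in the direction $V$, we get $\LL a(0)+G_{qq}\,V\cdot Ds_1=0$. Therefore
\begin{equation}\label{trans}
V\cdot D\omega=-V\cdot Ds_1>0\quad\text{at the origin}.
\end{equation}

Lemma~\ref{lm:cubic} gives a solution $\ell_2=\ell_1-c_1\omega^3$ of $\hat G(X,D\ell_2)=0$. Let $s_2=\sigma(X,D\ell_2)$. Then $s_2-s_1$ is a smooth multiple of $\omega^2$. In particular $b-s_2$ has the sign of $\omega$, and $V\cdot Ds_2<0$ at the origin. By \eqref{Gmin}, $G(X,D\ell_2,q)=\mu\,(q-s_2)^2$. We apply the lemma again, with $q$ among the parameters and $q-s_2$ in place of $\omega$, and obtain
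\begin{equation}\label{g2}
g_2(X,q)=\ell_2(X)-c_2(X,q)\,(q-s_2(X))^3,\qquad c_2>0,\qquad G(X,Dg_2,q)=0 .
\end{equation}

We now match $g_1$ and $g_2$. On the submanifold $Z=\{\omega(X)=0,\ q=b(X)\}$ we have $q=s_1=s_2$, and so
\[
g_1=g_2=\ell_1,\qquad Dg_1=Dg_2=D\ell_1,\qquad\partial_qg_1=\partial_qg_2=0 .
\]
Both functions solve the same first order equation in the variables $(X,q)$. Hence they agree, with their derivatives in $X$ and $q$, along the characteristic curves
\begin{equation}\label{curves}
X'=G_P(X,Dg_1,q),\qquad q'=0
\end{equation}
through $Z$. By \eqref{trans} these curves fill a hypersurface. Since $Db=0$ at the origin, this hypersurface is tangent there to $\{q=b\}$. So it is a graph $q=\beta(X)$, with $\beta=b$ on $\{\omega=0\}$. Along \eqref{curves} both $\omega$ and $q-s_2$ increase, and both vanish on $Z$. Thus $\beta\ge s_2$ where $\omega\ge0$.

\medskip
\emph{Step 5: case} (I), \emph{gluing.} Where $\omega(X)\le0$ we set $m=b$, $\ell=\ell_1$ and
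\[
g(X,q)=\begin{cases}\ell_1(X)&q\le b(X),\\ g_1(X,q)&q\ge b(X).\end{cases}
\]
Where $\omega(X)\ge0$ we set $m=s_2$, $\ell=\ell_2$ and
\[
g(X,q)=\begin{cases}\ell_2(X)&q\le s_2(X),\\ g_2(X,q)&s_2(X)\le q\le\beta(X),\\ g_1(X,q)&q\ge\beta(X).\end{cases}
\]
Fix a small $q_0>0$, and then a small $r>0$, so that all this makes sense for $|X|\le4r$, $|q|\le q_0$, $|\varepsilon|\le r$, with $|b|,|s_1|,|s_2|,|\beta|<q_0$. By Step 4, values and first derivatives agree on all the interfaces. Hence $g$ and $\ell$ are of class $C^1$ with Lipschitz derivatives, and $m$ is continuous. Moreover $m\le b$ and $D\ell\ne0$, and the following holds.
\begin{enumerate}
\item[(g1)] $g(X,\cdot)$ is concave, $g=\ell$ for $q\le m$, and $g_q<0$ for $q>m$.
\item[(g2)] $G(X,Dg,q)=0$ for $q\ge m$, and $G(X,Dg,q)\ge0$ for $q\le m$.
\end{enumerate}
Property (g1) follows from $\partial_q^2g_1<0$ and \eqref{g2}. For the inequality in (g2), note that $G(X,D\ell,\cdot)$ is convex and vanishes at $m$. Its minimum point is $s_1\ge m$ if $\omega\le0$, and $s_2=m$ if $\omega\ge0$.

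Let $\varepsilon>0$. By \eqref{hmax} and \eqref{signb}, $b(X)\ge0$ implies $|X|\le c\sqrt\varepsilon$. If $\beta(X)>0$, then a curve \eqref{curves} joins $X$ to a point $Y$ with $b(Y)=\beta(X)>0$. Since $t'=1$ and $x'$ is bounded on this curve, we get $|x|\le c'(|t|+\sqrt\varepsilon)$. We choose $\delta<r$, and then $\varepsilon$, so small that \eqref{far} holds and
\[
c\sqrt\varepsilon<\delta/2,\qquad c'(\delta+\sqrt\varepsilon)<r .
\]
Then $g=g_1$ for $|t|\le\delta$, $r\le|x|\le2r$ and $0\le q\le q_0$. We extend $g$ by $g_1$ for $|x|\ge r$ and define, for $|t|\le\delta$,
\[
u(X)=w(X)+\max_{0\le q\le q_0}\psi(X,q),\qquad\psi=q\,g(X,q).
\]

\medskip
\emph{Step 6: case} (I), \emph{conclusion.} For $|x|\ge r$, the function $\psi$ is uniformly concave in $q$ by \eqref{far}, and $u$ is a classical solution. Let $|x|\le2r$. By (g1), $qg_q$ is nonincreasing for $q\ge0$, so that
\begin{equation}\label{conc}
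\psi_q(X,q'')-\psi_q(X,q')\le g_q(X,q')\,(q''-q'),\qquad0\le q'<q''\le q_0 .
\end{equation}
Set $m^+=\max\{m,0\}$. Then $\psi(X,\cdot)$ is concave, equal to $q\ell$ on $[0,m^+]$, and strictly concave on $[m^+,q_0]$. There are two possibilities.

If $m(X)>0$ and $\ell(X)=0$, the set of maximum points is $[0,m]$. Then $D^-u(X)=\{Dw+qD\ell:0\le q\le m\}$, so $X$ is singular. By \eqref{FG} and (g2), $F\ge0$ on this segment.

Otherwise there is a unique maximum point $q$, and either $q=0$ or $q\ge m$. Then $X$ is regular and $F(X,Du)=q\,G(X,Dg,q)=0$.

We have proved \eqref{visc}, and also that
\[
\Sigma(u)=\{\ell=0,\ m>0\}\subset\{b>0\}\subset B_{\delta/2}.
\]
For $t=\pm\delta$ and $|x|\le2r$ we have $m\le b<0$, hence $g_q(X,0)<0$, and \eqref{conc} shows that $\psi$ is uniformly concave in $q$. So $u(\pm\delta,\cdot)$ has Lipschitz gradient.

It remains to see that $\Sigma(u)\ne\emptyset$. At the origin, $D\ell_1=P_0$ and $D\omega$ are linearly independent, by \eqref{trans} and $V\cdot P_0=0$. So the system $\ell_1=\omega=0$ has a solution $X_\varepsilon=O(\varepsilon)$. Since $h(X_\varepsilon)=O(\varepsilon^2)$, \eqref{signb} gives $m(X_\varepsilon)=b(X_\varepsilon)>0$ for small $\varepsilon>0$. Thus $\Sigma(u)$ is a nonempty open piece of the hypersurface $\{\ell=0\}$.
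\end{proof}

\section{A characterization of persistence}

We can now state the main result.

\begin{theorem}\label{th:main}
For $n\ge1$ and $H\in C^\infty(\R^n)$, the following are equivalent:
\begin{enumerate}
\item[(a)] $H$ has the persistence property;
\item[(b)] at no point does $D^2H$ have both a positive and a negative eigenvalue;
\item[(c)] $H$ is convex, or concave, or $H(p)=f(e\cdot p)+v\cdot p$ for some $f\in C^\infty(\R)$ and $e,v\in\R^n$ with $|e|=1$.
\end{enumerate}
\end{theorem}

The last case in (c) relies on the following fact, in which no assumption is made on the inflection points of the flux.

\begin{proposition}\label{pr:1d}
Let $f\in C^2(\R)$ and let $\rho$ be the entropy solution of $\rho_t+f(\rho)_x=0$ with a bounded Lipschitz initial datum $\rho_0$. If $\rho(T,\cdot)$ is continuous for some $T>0$, then $y\mapsto y+Tf'(\rho_0(y))$ is increasing.
\end{proposition}

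\begin{proof}[Proof of Theorem~\ref{th:main}]
Theorem~\ref{th:extinction} and the uniqueness of viscosity solutions show that (a) implies (b).

Assume (b). If $n=1$, then (c) is trivially true. If $n\ge2$, the graph of $H$ is a complete smooth hypersurface of $\R^{n+1}$ with nonnegative sectional curvature. By Sacksteder's theorem \cite{Sa}, such a hypersurface bounds a convex set unless it is flat. By the theorem of Hartman and Nirenberg \cite{HaN}, if it is flat then it is invariant under an $(n-1)$-dimensional space of translations. This gives (c).

Assume (c). If $H$ is convex, with Legendre transform $L$, then the Hopf formula \cite{BE} reads $u(t,x)=\min_\xi[u_0(x-t\xi)+tL(\xi)]$, and the minimum is attained in a fixed bounded set. So $u$ is Lipschitz and semiconcave, and Theorem~\ref{th:persistence} applies with $Q=(0,+\infty)\times\R^n$. Since a singular arc cannot reach $\partial Q$, it is defined for all later times. If $H$ is concave, we apply this argument to $-u$.

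In the remaining case, a rotation and the change of variables $x\to x-tv$ reduce us to $H(p)=f(p_1)$. For fixed $x_2,\dots,x_n$, the function $u$ is the viscosity solution of a one-dimensional problem, and $\rho=u_{x_1}$ is the corresponding entropy solution \cite{KR}. Suppose that $u$ has no singular point at time $T$. Then $\rho(T,\cdot)$, which has locally bounded variation, has no jumps and is continuous. By Proposition~\ref{pr:1d}, for $t<T$ the first component of the Lipschitz map $y\mapsto y+tDH(\nabla u_0(y))$ increases in $y_1$ at a rate at least $1-t/T$. The other components are $y_2,\dots,y_n$, so this map is a bi-Lipschitz homeomorphism of $\R^n$. The method of characteristics then gives a Lipschitz $C^1$ solution on $[0,T)\times\R^n$, which coincides with $u$. Hence $u$ has no singular point before time $T$, and (a) follows.
\end{proof}

We turn to Proposition~\ref{pr:1d}. Recall from \cite{Da} that $\rho$ has locally bounded variation, both in $(t,x)$ and for each fixed $t$. Moreover, at almost every jump point the speed $\sigma$ and the left and right traces $\rho_-,\rho_+$ satisfy
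\begin{equation}\label{lax}
f'(\rho_-)\ge\sigma\ge f'(\rho_+).
\end{equation}
Let $Y_t(x)=x-tf'(\rho(t,x))$ be the foot of the backward line through $(t,x)$ with the characteristic speed. The next lemma is a backward uniqueness statement. Its proof uses a logarithmic functional, an idea familiar from the theory of flows of rough vector fields \cite{CDL}.

\begin{lemma}\label{lm:log}
For every $t_1>0$ we have $\rho(t_1,x)=\rho_0(Y_{t_1}(x))$ at almost every point $x$ where $Y_{t_1}'(x)>0$.
\end{lemma}

\begin{proof}
The function $\rho(t_1,\cdot)$ is differentiable almost everywhere. By the Lusin--Whitney approximation theorem, it is enough to prove the claim on a Borel set $E$ where $\rho(t_1,\cdot)$ coincides with some $r\in C^1(\R)$, and which lies inside a compact interval $I$ where $1-t_1(f'\circ r)'>0$. The lines
\[
x(t,z)=z-(t_1-t)f'(r(z)),\qquad0\le t\le t_1,\ z\in I,
\]
satisfy $x_z\ge c>0$ and foliate a trapezoid $\Delta$. Define $\bar\rho\in C^1(\Delta)$ by $\bar\rho(t,x(t,z))=r(z)$, and set $\bar v=f'(\bar\rho)$ and $d=\rho-\bar\rho$. Let $c_0$ be a bound for $|f''|$ on an interval containing the values of $\rho$ and $\bar\rho$. The function $\lambda(\xi)=\log\sqrt{\varepsilon^2+\xi^2}$ satisfies
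\begin{equation}\label{loglip}
|\xi\lambda'(\xi)|\le1,\qquad|\xi|\big(\lambda(\xi')-\lambda(\xi)\big)\le|\xi'-\xi|\qquad\forall\,\xi,\xi'\in\R .
\end{equation}
We claim that, in the sense of measures in the interior of $\Delta$,
\begin{equation}\label{logineq}
D_t\lambda(d)+\bar v\,D_x\lambda(d)\ge-c_0|D_x\rho| .
\end{equation}
By the chain rule in $BV$ \cite{AFP}, the diffuse part of the left-hand side is $\lambda'(d)(\bar v-f'(\rho))$ times the diffuse part of $D_x\rho$. This factor is at most $c_0$ in absolute value, by \eqref{loglip}. On the jump set, the density of the left-hand side with respect to $dt$ is
\[
(\bar v-\sigma)\big(\lambda(d_+)-\lambda(d_-)\big).
\]
If $\bar v\ge\sigma$, then \eqref{lax} gives $\bar v-\sigma\le c_0|d_+|$. If $\bar v\le\sigma$, it gives $\sigma-\bar v\le c_0|d_-|$. In both cases, by \eqref{loglip}, the density is at least $-c_0|\rho_+-\rho_-|$. This proves \eqref{logineq}.

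We pass to the coordinates $(t,z)$ and integrate \eqref{logineq} over $(0,t_1)\times E$. Since $d(t_1,\cdot)=0$ on $E$, we obtain
\[
\frac12\int_E\log\Big(1+\frac{d(0,x(0,z))^2}{\varepsilon^2}\Big)dz\le\frac{c_0}c\,|D_x\rho|(\Delta).
\]
Letting $\varepsilon\to0$ we conclude that $d(0,x(0,z))=0$ for almost every $z\in E$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:1d}]
The function $Y=Y_T$ is continuous and has locally bounded variation. We first show that the measure $(DY)^+$ is concentrated on the closed set
\[
\mathcal G=\{x\in\R:\ \rho(T,x)=\rho_0(Y(x))\}.
\]
On the set $Z=\{x:f''(\rho(T,x))=0\}$ the chain rule gives $DY=dx$. So $(DY)^+(Z\setminus\mathcal G)=0$ by Lemma~\ref{lm:log}.

To treat the complement of $Z$, choose $t_j\uparrow T$ such that the measures $|D_x\rho(t_j,\cdot)|$ converge weakly to a Radon measure. Its atoms are countably many, and hence negligible for $DY$. Let $\bar x\notin Z$ not be an atom. For large $j$, the oscillation of $\rho(t_j,\cdot)$ is as small as we wish on a fixed small interval around $\bar x$. By finite speed of propagation and the maximum principle, for a suitable $j$ the solution coincides, near $[t_j,T]\times\{\bar x\}$, with an entropy solution on $[t_j,T]\times\R$ whose values lie in an interval where $f''\ne0$.

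The theory of genuinely nonlinear equations \cite[Chapter~11]{Da} now applies. For $x$ in an open interval $J\ni\bar x$, the solution is constant on the segment $t\mapsto x-(T-t)f'(\rho(T,x))$, $t\in(t_j,T]$, and these segments are pairwise disjoint. Let $t^*=(t_j+T)/2$, and let $\zeta(x)$ be the position of the segment at time $t^*$. Then $\zeta$ is an increasing homeomorphism of $J$ onto an interval. Since the segments do not meet, $Y_{t^*}$ is Lipschitz on $\zeta(J)$. Moreover $Y=Y_{t^*}\circ\zeta$ and $\rho(T,\cdot)=\rho(t^*,\zeta(\cdot))$ on $J$. By Lemma~\ref{lm:log},
\[
(DY)^+(J\setminus\mathcal G)=\int_{\zeta(J\setminus\mathcal G)}(Y_{t^*}')^+\,dx=0 .
\]
Countably many such intervals $J$ cover the points under consideration, so $(DY)^+(\R\setminus\mathcal G)=0$.

Thus $Y$ is nonincreasing on every component of $\R\setminus\mathcal G$. Since $Y(x)-x$ is bounded, for every $y\in\R$ there is a smallest point $x(y)$ at which $Y=y$, and $x(y)$ increases with $y$. We have $Y<y$ to the left of $x(y)$, so $x(y)\in\mathcal G$. Therefore
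\[
x(y)=y+Tf'\big(\rho(T,x(y))\big)=y+Tf'(\rho_0(y)),
\]
and the proof is complete.
\end{proof}

\end{document}
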